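\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,multirow,microtype}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{definition}{Definition}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Ex}{\operatorname{Ex}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Covering Metric Spaces by Fewer Trees:\\ Tight Ramsey Covers and the Role of Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a \emph{tree cover} of a metric space, each distance is approximated by at least one of a few trees. In a \emph{Ramsey} tree cover, a single tree approximates all the distances from any given point. Bartal, Fandina and Neiman showed that the best distortion of a Ramsey cover of $n$ points by $k$ trees lies between $\Omega(n^{1/k})$ and $O(n^{1/k}\log^{1-1/k}n)$.

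We obtain distortion $O(k\,n^{1/k})$, which is optimal for every fixed $k$. For ordinary tree covers, it follows that the optimal distortion is $\Theta(\sqrt n)$ with two trees and $\Theta(n^{1/4})$ with three. With $k$ trees we obtain $O(k^2\,n^{(4+o(1))/k^2})$, whose exponent is within a factor $4+o(1)$ of the known lower bound. Finally, we prove that distortion independent of $n$ requires at least $D$ trees in $\R^D$, where $D+1$ trees suffice. For doubling metrics of Assouad dimension at most $s$, the number of trees required is exactly $\lfloor s\rfloor+1$.
\end{abstract}

\section{Introduction}

Many metric problems are easy on trees, which makes it attractive to replace a metric space by a tree. This can be costly: any tree distorts the $n$-cycle by a factor $\Omega(n)$ \cite{RR98}. This paper concerns how much is gained from a small number of additional trees.

An edge-weighted tree $T$ with $X\subseteq V(T)$ \emph{dominates} a metric space $(X,d)$ if $d_T\ge d$ on $X$.

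\begin{definition}[Tree cover]
An \emph{$(\alpha,k)$-tree cover} of a finite metric space $(X,d)$ consists of dominating trees $T_1,\dots,T_k$ with $\min_i d_{T_i}(x,y)\le\alpha\, d(x,y)$ for all $x,y\in X$. We call $\alpha$ its \emph{distortion} and $k$ its \emph{size}. The cover is \emph{Ramsey} if for each $x$ there is an $i$ such that $d_{T_i}(x,y)\le\alpha\, d(x,y)$ for all $y$.
\end{definition}

Steiner vertices are allowed, so every finite ultrametric counts as a tree. They can be removed at the price of a factor $8$ in the distortion \cite{G01}.

\subsection{Tree Covers}

Bartal, Fandina and Neiman \cite{BFN22} asked for the best distortion that $k$ trees achieve on general $n$-point metrics, and singled out the case $k=2$. Chen, Tan and Xu \cite{CTX26} proved the lower bound $\Omega_k(n^{1/2^{k-1}})$, and Chen, Huang, Tan and Xu \cite{CHTX26} proved $\Omega_k(n^{1/(k-1)^2})$ for $k\ge3$. Petruschka, Petruschka and Tzalik \cite{PPT26} then gave the upper bound $n^{O(1/k^2)}\log n$, and $O(n^{1/4}\log^{3/4}n)$ for three trees. Their proof, which does not try to optimize constants, gives an exponent of about $225/k^2$ at best.

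In spaces of bounded dimension, enough trees give distortion independent of $n$. Le, Pham, Than and Tran \cite{LPTT26} asked how many are needed for Euclidean and doubling metrics, and suggested that the answer for $\R^D$ is $D$. This is true in the plane \cite{BKT25,CTX26,LMSZ26}, and three trees are necessary in $\R^3$ \cite{CTX26,LPTT26}. For large $D$ the known lower bounds were far below $D$. A bound of $(D+1)/2$ was known only for a more demanding notion of cover \cite{BKT25}.

\subsubsection{Our results}
For general metrics we determine the distortion of two and of three trees up to a constant factor (Corollary~\ref{cor:small}). For large $k$ we lower the exponent to $(4+o(1))/k^2$ (Theorem~\ref{thm:general}).

We also show that the number of trees needed for bounded distortion is at least the topological dimension (Theorem~\ref{thm:dim}). In particular $\R^D$ needs $D$ trees, which is the lower bound suggested in \cite{LPTT26}. For doubling metrics we obtain the exact answer in terms of the Assouad dimension (Theorem~\ref{thm:doubling}). In terms of the doubling constant $\lambda$, we find that $\Omega(\log\lambda)$ trees are needed for \emph{every} distortion $\alpha$, whereas the bound $\Omega(\lambda^{1/\alpha})$ of \cite{BFN22} is trivial once $\alpha\ge\log\lambda$. Table~\ref{tab:results} collects the bounds.

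\begin{table}[ht]
\centering\small
\begin{tabular}{|l|l|l|l|}
\hline
Setting & Reference & Number of trees & Distortion\\
\hline\hline
\multirow{4}{*}{General metrics}
 & \cite{CHTX26} & $k\ge3$ & $\Omega_k(n^{1/(k-1)^2})$\\
 & \cite{PPT26} & $k$ & $n^{O(1/k^2)}\log n$\\
 & \textbf{New} & $k$ & $O(k^2n^{(4+o(1))/k^2})$\\
 & \cite{CTX26,PPT26}+\textbf{New} & $2$;\ \ $3$ & $\Theta(n^{1/2})$;\ \ $\Theta(n^{1/4})$\\
\hline
\multirow{2}{*}{Assouad dimension $\le s$}
 & \cite{LR15,LPTT26} & $\lfloor s\rfloor+1$ suffice & bounded\\
 & \textbf{New} & $\lfloor s\rfloor+1$ are needed & bounded\\
\hline
$\R^D$ & \textbf{New} & $D$ are needed & bounded\\
\hline
\multirow{3}{*}{General metrics, Ramsey}
 & \cite{BFN22} & $k$ & $\Omega(n^{1/k})$\\
 & \cite{BFN22} & $k$ & $O(n^{1/k}\log^{1-1/k}n)$\\
 & \textbf{New} & $k$ & $O(k\,n^{1/k})$\\
\hline
\end{tabular}
\caption{Earlier and new bounds. ``Bounded'' means independent of the number of points.}
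\label{tab:results}
\end{table}

\subsection{Ramsey Tree Covers}

Ramsey covers grew out of the metric Ramsey problem \cite{BLMN05}. By repeatedly extracting large, almost ultrametric subsets, Mendel and Naor \cite{MN07} obtained distortion $O(\alpha)$ with $O(\alpha n^{1/\alpha})$ trees. With $k$ trees this method yields distortion $O(n^{1/k}\log^{1-1/k}n)$, and $\Omega(n^{1/k})$ is necessary even for planar doubling metrics \cite{BFN22}.

\subsubsection{Our results}
We construct Ramsey covers of size $k$ and distortion $20k\,n^{1/k}$ (Theorem~\ref{thm:ramsey}). This closes the gap for every fixed $k$, for general, planar and doubling metrics alike. Up to a constant factor, it is at least as good as the earlier bound for all $k\le\log n$.

\subsection{Overview of Techniques}

\noindent\textbf{Ramsey covers.} We build all the trees together, from large scales to small. Each step removes a separating set of locally minimum weight from one tree, and multiplies the weights of its points by about $n^{1/k}$. The total weight may grow. However, we only track the weight of balls whose radius shrinks with the scale, and the growth inside a ball is paid for by the annulus that it sheds. Comparing a minimal separator with spheres is an idea from work on Urysohn width by Papasoglu \cite{P20} and Nabutovsky \cite{N22}; discrete versions appear in \cite{AK21,P23}. What we add is one weight function shared by all trees and all scales.

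\smallskip
\noindent\textbf{General covers.} As in \cite{PPT26}, each output tree lets every point choose one of about $k^2$ ultrametrics, guided by its nearest points of various types. We exploit the fact that our construction makes each point good in many ultrametrics. A point makes a predictable choice in about half of the trees. It uses the other half to meet points of other types, on a schedule given by Hall's theorem. The pattern resembles the wall quorum systems of \cite{PW97}.

\smallskip
\noindent\textbf{Lower bounds.} The arguments of \cite{CTX26,CHTX26} apply a fixed-point theorem at a single scale. We use all scales. In a limit of covers, the places where one tree is discontinuous must be handled by the remaining trees, and these places separate the space. An induction then shows that each tree accounts for at most one dimension.

\subsection{Related Work}
Covers with distortion $1+\eps$ are studied in \cite{ADMSS95,CCLMST24} for Euclidean spaces and in \cite{BFN22,LLS25} for doubling metrics. For graphs that exclude a fixed minor, three trees give bounded distortion \cite{LPTT26}.

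\subsection{Organization}
Section~\ref{sec:ramsey} treats Ramsey covers, and Section~\ref{sec:general} treats ordinary covers of general metrics. Section~\ref{sec:lower} contains the results on Euclidean and doubling metrics. Section~\ref{sec:open} lists the gaps that remain.

\section{Tight Ramsey Tree Covers for General Metrics}\label{sec:ramsey}

\begin{theorem}\label{thm:ramsey}
For every $k\ge1$, every $n$-point metric space has a Ramsey tree cover by $k$ ultrametrics with distortion at most $20k\,n^{1/k}$. It can be found deterministically in time polynomial in $n$, $k$ and the logarithm of the aspect ratio.
\end{theorem}

We prove a more general statement, which is also the input to Section~\ref{sec:general}.

\begin{theorem}\label{thm:robust}
Let $(X,d)$ have $n$ points, let $M\ge m\ge1$ be integers, and put $\alpha=10M n^{1/m}$. There are nonempty sets $X_1,\dots,X_M\subseteq X$ and dominating ultrametrics $\rho_1,\dots,\rho_M$ on $X$ such that each point is missing from fewer than $m$ of the sets, and
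\begin{equation}\label{eq:rho}
\rho_i(x,y)\le\alpha\,\bigl(d(x,y)+d(x,X_i)+d(y,X_i)\bigr)\qquad\text{for all $i$ and all $x,y\in X$.}
\end{equation}
\end{theorem}

Balls $B(x,r)$ are closed. The \emph{$w$-components} of $Y\subseteq X$ are the connected components of the graph on $Y$ that joins points at distance at most $w$. For a weight function $\phi$ we write $\phi(Y)=\sum_{y\in Y}\phi(y)$.

\begin{lemma}\label{lem:cut}
Let $\phi$ assign positive integer weights to a finite metric space $X$. Let $\beta\ge2$ be an integer, let $r\ge0$ and $w>0$, and put $R=r+(\beta-1)w$. There is a set $S\subseteq X$ with the following properties.
\begin{enumerate}
\item Every $w$-component of $X\setminus S$ has diameter at most $2R$.
\item If $\phi'$ equals $\beta\phi$ on $S$ and $\phi$ elsewhere, then $\phi'(B(x,r))\le\phi(B(x,R))$ for all $x\in X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $S$ a \emph{cut} if it has the first property. For $x\in X$ and $1\le j\le\beta-1$, let
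\[
A_{x,j}=B(x,r+jw)\setminus B(x,r+(j-1)w).
\]
If $S$ is a cut, then so is $S'=(S\setminus B(x,r))\cup A_{x,j}$. Indeed, a $w$-component of $X\setminus S'$ cannot cross the annulus $A_{x,j}$. If it lies inside the annulus, it is contained in $B(x,R)$. If it lies outside, it is contained in a $w$-component of $X\setminus S$.

Start from the cut $S=X$, and make such replacements as long as one of them decreases $\phi(S)$. After at most $\phi(X)$ replacements we have $\phi(S\cap B(x,r))\le\phi(A_{x,j})$ for all $x$ and $j$. Hence
\[
\phi'(B(x,r))=\phi(B(x,r))+(\beta-1)\,\phi(S\cap B(x,r))\le\phi(B(x,r))+\sum_{j=1}^{\beta-1}\phi(A_{x,j})=\phi(B(x,R)).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:robust}]
Assume $n\ge2$. Let $d_{\min}$ and $d_{\max}$ be the extreme positive distances, and let $\beta=\lfloor n^{1/m}\rfloor+1$. Start with $\phi\equiv1$. For $j$ from $\lceil\log_2 d_{\max}\rceil$ down to $\lceil\log_2 d_{\min}\rceil$, and within each $j$ for $i=1,\dots,M$, apply Lemma~\ref{lem:cut} with
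\[
w=2^j,\qquad r=(2M-i)(\beta-1)2^j,\qquad R=(2M-i+1)(\beta-1)2^j .
\]
Call the resulting cut $S_{i,j}$, and replace $\phi$ by $\phi'$.

The value of $r$ in each step equals the value of $R$ in the next one, also when $j$ decreases. Initially every ball has weight at most $n$. By induction, after each step every ball of the current radius $r$ has weight at most $n$. In particular $\phi(x)\le n<\beta^m$ throughout, so each point belongs to fewer than $m$ cuts in total.

Put $X_i=X\setminus\bigcup_jS_{i,j}$; if this is empty, let $X_i$ be an arbitrary singleton. For $u,v\in X_i$, let $\tau_i(u,v)$ be the least $w\ge0$ for which $u$ and $v$ share a $w$-component of $X_i$. This is an ultrametric, and $\tau_i\le d$. For $u\ne v$, take $j$ with $2^{j-1}<\tau_i(u,v)\le2^j$. This $j$ is one of the scales above, and $u,v$ share a $2^j$-component of $X\setminus S_{i,j}$. Thus
\[
d(u,v)\le4M(\beta-1)2^j\le(\alpha-2)\,\tau_i(u,v).
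\]

We extend $\tau_i$ to $X$ through nearest points, as in \cite{MN07}. Let $p(x)$ be a point of $X_i$ nearest to $x$, and for $x\ne y$ set
\[
\rho_i(x,y)=\alpha\cdot\max\{d(x,X_i),\ d(y,X_i),\ \tau_i(p(x),p(y))\}.
\]
This is an ultrametric. It dominates because
\[
d(x,y)\le d(x,X_i)+d(y,X_i)+(\alpha-2)\,\tau_i(p(x),p(y)).
\]
Finally, $\tau_i(p(x),p(y))\le d(p(x),p(y))\le d(x,y)+d(x,X_i)+d(y,X_i)$, which gives \eqref{eq:rho}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ramsey}]
Take $M=m=k$. Each $x$ lies in some $X_i$, and then \eqref{eq:rho} gives $\rho_i(x,y)\le2\alpha\,d(x,y)$ for all $y$. Since $\phi(X)\le n^2$ at all times, each application of Lemma~\ref{lem:cut} takes polynomial time.
\end{proof}

\begin{corollary}\label{cor:small}
The optimal worst-case distortion of a tree cover of $n$ points is $\Theta(n^{1/2})$ with two trees and $\Theta(n^{1/4})$ with three trees.
\end{corollary}

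\begin{proof}
The lower bounds are the cases $k=2,3$ of the bound $\Omega_k(n^{1/2^{k-1}})$ of \cite{CTX26}. For two trees, use Theorem~\ref{thm:ramsey}. For three, use it with $k=4$: by \cite[Section 2]{PPT26}, a Ramsey cover of size $4$ yields a tree cover of size $3$ with the same distortion.
\end{proof}

\section{Tree Covers for General Metrics with Exponent $(4+o(1))/k^2$}\label{sec:general}

\begin{theorem}\label{thm:general}
For every $\delta>0$ there is a $k_0$ such that for all $k\ge k_0$ and all $n$, every $n$-point metric space has a tree cover of size $k$ with distortion at most $60k^2\,n^{(4+\delta)/k^2}$.
\end{theorem}

We use the following result to handle some exceptional pairs, at a cost of $o(k)$ trees.

\begin{theorem}[\cite{PPT26}]\label{thm:ppt}
A metric space with a Ramsey tree cover of size $q$ and distortion $\gamma$ has a tree cover of size $O(\sqrt q)$ and distortion $3\gamma$.
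\end{theorem}

Fix $0<\eps<1/50$ and put $\ell=\lceil\eps^{-2}\rceil$. Let $k$ be large in terms of $\eps$; in particular $\eps k\ge2\ell+1$.

\begin{claim}\label{clm:sets}
There are sets $H_1,\dots,H_k\subseteq[k]$ such that for every $U\subseteq[k]$, the set
\[
\Ex(U)=\bigl\{b\in[k]:\ \bigl||H_b\cap U|-|U|/2\bigr|>\eps k\bigr\}
\]
has at most $\ell$ elements.
\end{claim}

\begin{proof}
Choose the sets independently and uniformly. By Hoeffding's inequality, $\Pr[b\in\Ex(U)]\le2e^{-2\eps^2k}$ for fixed $b$ and $U$. So the claim fails with probability at most $2^k\bigl(2k\,e^{-2\eps^2k}\bigr)^{\ell}<1$.
\end{proof}

\noindent\textbf{Construction.}
Apply Theorem~\ref{thm:robust} with $M=k^2$ and $m=\lfloor(1/4-7\eps)k^2\rfloor$, so that $\alpha=10k^2n^{1/m}$. Index its sets and ultrametrics as $X_{b,t}$ and $\rho_{b,t}$, with $b,t\in[k]$. Let $G_b(x)=\{t\in H_b: x\in X_{b,t}\}$.

\begin{claim}\label{clm:type}
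For every $x\in X$ there is a $b\in[k]$ with $|G_b(x)|\ge b/2+5\eps k$.
\end{claim}

\begin{proof}
Claim~\ref{clm:sets} with $U=[k]$ gives $\sum_b|H_b|\ge k^2/2-\eps k^2-\ell k$. If no such $b$ existed, the number of sets missing $x$ would be at least
\[
\sum_{b=1}^k\Bigl(|H_b|-\frac b2-5\eps k\Bigr)\ge\frac{k^2}4-6\eps k^2-(\ell+1)k\ge m,
\]
contrary to Theorem~\ref{thm:robust}.
\end{proof}

Fix one such $b$ as the \emph{type} of $x$, and put $G(x)=G_b(x)$. The \emph{list} of $x$ is $L(x)=\Ex(G(x))$, a set of at most $\ell$ types.

Orient all pairs of types as follows: for $a<b$, write $a\to b$ if $a+b$ is odd, and $b\to a$ otherwise. No type has two consecutive integers as out-neighbors. So each type has at most $b/2+1$ out-neighbors in $\{1,\dots,b\}$.

Let $x$ have type $a$. For a type $b\ne a$, let $z_b(x)$ be a point nearest to $x$ among the points $z$ of type $b$ with $a\notin L(z)$, if there are any. Call $b$ a \emph{target} of $x$ if $z_b(x)$ exists and either $a\to b$ or $b\in L(x)$.

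\begin{claim}\label{clm:hall}
The targets $b$ of $x$ can be assigned distinct indices $t_b(x)\in G(z_b(x))\setminus H_a$.
\end{claim}

\begin{proof}
Put $O_b=G(z_b(x))\setminus H_a$, a subset of $H_b$. Since $a\notin L(z_b(x))$,
\begin{equation}\label{eq:options}
|O_b|\ge\tfrac12|G(z_b(x))|-\eps k\ge\tfrac b4+\tfrac32\eps k .
\end{equation}
We check Hall's condition. Let $S$ be a nonempty set of targets, and let $U=\bigcup_{b\in S}O_b$. If $S\subseteq\Ex(U)$, then $|S|\le\ell\le|U|$ by \eqref{eq:options}.

Otherwise, let $b$ be the largest element of $S\setminus\Ex(U)$. Then $|O_b|\le|H_b\cap U|\le|U|/2+\eps k$, so \eqref{eq:options} gives $|U|\ge b/2+\eps k$. Each element of $S$ lies in $\Ex(U)$, or lies in $L(x)$, or is an out-neighbor of $a$ in $\{1,\dots,b\}$. Hence $|S|\le2\ell+b/2+1\le|U|$.
\end{proof}

For $t\in[k]$ and $x$ of type $a$, define the label $f_t(x)$ to be $b$ if $t=t_b(x)$ for a target $b$ of $x$, and to be $a$ otherwise. In particular,
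\begin{equation}\label{eq:host}
f_t(x)=a\qquad\text{whenever $x$ has type $a$ and $t\in H_a$.}
\end{equation}
Let $T_t$ be the ultrametric that equals $\rho_{b,t}$ on each class $f_t^{-1}(b)$, and takes one sufficiently large value on all pairs from different classes. It dominates $X$.

\medskip
\noindent\textbf{Analysis.}
Call a pair $x,y$ of distinct types $a,b$ \emph{exceptional} if $b\in L(x)$ and $a\in L(y)$.

\begin{lemma}\label{lem:regular}
Every pair that is not exceptional has distortion at most $4\alpha$ in one of $T_1,\dots,T_k$.
\end{lemma}

\begin{proof}
Let $x,y$ have types $a,b$. If $a=b$, take any $t\in G(x)$. Both points have label $a$ by \eqref{eq:host}, and $x\in X_{a,t}$, so \eqref{eq:rho} gives distortion at most $2\alpha$.

Let $a\ne b$. After possibly exchanging $x$ and $y$, we may assume that $a\notin L(y)$ and that either $a\to b$ or $b\in L(x)$. Indeed, if exactly one of $b\in L(x)$ and $a\in L(y)$ holds, we arrange that it is the first. If neither holds, we arrange that $a\to b$.

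Now $y$ is a candidate for $z_b(x)$. So $b$ is a target of $x$, and $z=z_b(x)$ satisfies $d(x,z)\le d(x,y)$. Let $t=t_b(x)$. Then $f_t(x)=b$ by definition, and $f_t(y)=b$ by \eqref{eq:host}, as $t\in G(z)\subseteq H_b$. Since $z\in X_{b,t}$,
\[
d_{T_t}(x,y)=\rho_{b,t}(x,y)\le\alpha\bigl(d(x,y)+d(x,z)+d(y,z)\bigr)\le4\alpha\,d(x,y).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:exceptional}
There are $O(\ell^2\sqrt k\log k)$ dominating trees such that every exceptional pair has distortion at most $6\alpha$ in one of them.
\end{lemma}

\begin{proof}
Write the types in binary. Fix a bit position $p$ and indices $i,j\in[\ell]$. For types $a,b$ whose $p$-th bits are $0$ and $1$ respectively, let $Y_{a,b}$ consist of the points of type $a$ whose list has $b$ as its $i$-th element, together with the points of type $b$ whose list has $a$ as its $j$-th element. These sets are pairwise disjoint.

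Every point of $Y_{a,b}$ lies in some $X_{a,t}$ or $X_{b,t}$. So the $2k$ corresponding ultrametrics form a Ramsey cover of $Y_{a,b}$ with distortion $2\alpha$. Theorem~\ref{thm:ppt} turns it into a cover by $O(\sqrt k)$ trees with distortion $6\alpha$. By disjointness, we can join one tree from each $Y_{a,b}$, and all remaining points, with long edges. This gives $O(\sqrt k)$ dominating trees on $X$ for the triple $(p,i,j)$.

There are $O(\ell^2\log k)$ triples. Each exceptional pair lies in a common set $Y_{a,b}$ for one of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Lemmas~\ref{lem:regular} and~\ref{lem:exceptional} give a cover of size $k+O(\ell^2\sqrt k\log k)$ and distortion $60k^2n^{1/m}$. Given a large budget of $K$ trees, use $k=\lfloor(1-\eps)K\rfloor$. The size is then at most $K$, and $1/m\le(4+O(\eps))/K^2$. It remains to choose $\eps$ small in terms of $\delta$.
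\end{proof}

\section{Lower Bounds for Euclidean and Doubling Metrics}\label{sec:lower}

Call a metric space \emph{$k$-coverable} if there is an $\alpha<\infty$ such that each of its finite subsets has an $(\alpha,k)$-tree cover. We write $\dim$ for topological (covering) dimension.

\begin{theorem}\label{thm:dim}
Let $X$ be a compact metric space with $\dim X<\infty$. If $X$ is $k$-coverable, then $k\ge\dim X$. If in addition every Lipschitz path in $X$ is constant, then $k\ge\dim X+1$.
\end{theorem}

We use these classical facts about separable metric spaces; see \cite[Chapters III, IV and VI]{HW41}.
\begin{itemize}
\item[(D1)] Dimension is a topological invariant and is monotone under inclusion. Only the empty set has dimension $-1$, and $\dim[0,1]^D=D$.
\item[(D2)] A countable union of closed sets of dimension at most $q$ has dimension at most $q$.
\item[(D3)] A compact space of finite dimension $q\ge1$ contains a \emph{Cantor manifold} of dimension $q$. This is a compact set $C$ with $\dim C=q$ such that $C\setminus S$ is connected for every closed $S\subseteq C$ with $\dim S\le q-2$.
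\end{itemize}
An \emph{$\R$-tree} is a metric space in which any two points are joined by a unique arc, and this arc is isometric to an interval. Tree metrics satisfy the four-point condition
\[
\rho(x,y)+\rho(z,u)\le\max\{\rho(x,z)+\rho(y,u),\ \rho(x,u)+\rho(y,z)\}.
\]
Conversely, any metric satisfying it embeds isometrically in a complete $\R$-tree \cite[Chapter 3]{E08}.

\subsection{A Limit of Tree Covers}

Let $(X,d)$ be as in Theorem~\ref{thm:dim}, and let $Q=\{x_1,x_2,\dots\}$ be a countable dense subset. Take an $(\alpha,k)$-tree cover of each set $\{x_1,\dots,x_j\}$. Along a diagonal subsequence, the distance in the $t$-th tree converges in $[0,\infty]$, for every $t\in[k]$ and every pair in $Q$.

Fix $t$. Being at finite limit distance is an equivalence relation on $Q$. Each class satisfies the four-point condition, and so embeds in an $\R$-tree. Attach these trees to a new root by segments of length $\diam X$, and take the completion. We obtain complete $\R$-trees $(T_t,\rho_t)$, each containing a copy of $Q$, such that
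\begin{equation}\label{eq:limit}
d(x,y)\le\min_{t\in[k]}\rho_t(x,y)\le\alpha\,d(x,y)\qquad\text{for all }x,y\in Q.
\end{equation}

Below, closures and neighborhoods are taken in $(X,d)$ unless stated otherwise. The next lemma describes the places at which a tree keeps two sets apart.

\begin{lemma}\label{lem:split}
Let $A,B\subseteq Q$, let $\rho$ be a metric on $Q$, and let $\eta>0$. Let $K_\eta$ be the set of all $z\in X$ such that every neighborhood of $z$ contains points $a\in A$ and $b\in B$ with $\rho(a,b)>3\eta$. Then $K_\eta$ is closed. It is covered by countably many sets $\overline{A'}\cap\overline{B'}$, where $A'\subseteq A$, $B'\subseteq B$, and $\rho>\eta$ on $A'\times B'$.
\end{lemma}

\begin{proof}
That $K_\eta$ is closed is immediate. For $c\in Q$, let
\[
U_c=\{x\in Q:\rho(c,x)\le\eta\},\qquad V_c=\{x\in Q:\rho(c,x)>2\eta\}.
\]
First take the countably many pairs $(A\cap U_c,\,B\cap V_c)$ and $(A\cap V_c,\,B\cap U_c)$. Let $K'$ be the part of $K_\eta$ that they leave uncovered. We cover $K'$ with one more pair.

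For $z\in K'$, choose $a_i\in A$ and $b_i\in B$ converging to $z$, with $\rho(a_i,b_i)>3\eta$. If some $U_c$ contained $a_i$ for infinitely many $i$, the corresponding $b_i$ would lie in $V_c$, and $z$ would be covered. The same holds with $a_i$ and $b_i$ exchanged. Consequently, an open set that meets $K'$ contains points of $A$, and points of $B$, outside any prescribed finite union of sets $U_c$.

Let $W_1,W_2,\dots$ be the members of a countable base of $X$ that meet $K'$. For $j=1,2,\dots$, pick $a'_j\in A\cap W_j$ and then $b'_j\in B\cap W_j$, each at $\rho$-distance more than $\eta$ from all points picked earlier. Both $A'=\{a'_j\}_j$ and $B'=\{b'_j\}_j$ have $K'$ in their closure.
\end{proof}

\subsection{Each Tree Accounts for One Dimension}

For $I\subseteq[k]$ and $A,B\subseteq Q$, say that $I$ \emph{serves} $(A,B)$ if for all $a\in A$ and $b\in B$ there is a $t\in I$ with $\rho_t(a,b)\le\alpha\,d(a,b)$. Let $e=1$ if all Lipschitz paths in $X$ are constant, and $e=0$ otherwise. By \eqref{eq:limit}, $[k]$ serves $(Q,Q)$. So Theorem~\ref{thm:dim} is a special case of the following lemma.

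\begin{lemma}\label{lem:induction}
If $I$ serves $(A,B)$, then $\dim(\overline A\cap\overline B)\le|I|-e$.
\end{lemma}

\begin{proof}
We use induction on $|I|$. If $I=\emptyset$, then $A$ or $B$ is empty and the bound holds. Otherwise, fix $t\in I$ and write $(T,\rho)=(T_t,\rho_t)$. Let $Z=\overline A\cap\overline B$ and $q=\dim Z$. Suppose for a contradiction that $q\ge|I|+1-e$. Note that $q\ge1$.

\smallskip
\emph{The discontinuities of $T$ have small dimension.} Consider a pair $(A',B')$ from Lemma~\ref{lem:split}, and cover $X$ by finitely many open sets $W$ of diameter at most $\eta/\alpha$. For $a\in A'\cap W$ and $b\in B'\cap W$ we have $\rho(a,b)>\eta\ge\alpha\,d(a,b)$. Thus $I\setminus\{t\}$ serves $(A'\cap W,\,B'\cap W)$. By induction,
\[
\dim\bigl(\overline{A'\cap W}\cap\overline{B'\cap W}\bigr)\le|I|-1-e\le q-2 .
\]
As the sets $W$ are open, these closed sets cover $\overline{A'}\cap\overline{B'}$. By (D1) and (D2), $\dim K_\eta\le q-2$. So $K=\bigcup_{j\ge1}K_{1/j}$ is a countable union of closed sets of dimension at most $q-2$.

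\smallskip
\emph{The rest of $Z$ embeds in $T$.} Let $z\in Z\setminus K$. For each $j$, there is an open neighborhood $W$ of $z$ such that $\rho\le3/j$ on $(A\cap W)\times(B\cap W)$. Both factors are nonempty, so $A\cap W$ has $\rho$-diameter at most $6/j$. Since $T$ is complete, all sequences in $A$ that converge to $z$ in $X$ have a common limit $g(z)$ in $T$. The same neighborhoods show that $g\colon Z\setminus K\to T$ is continuous. By \eqref{eq:limit},
\begin{equation}\label{eq:expand}
\rho(g(z),g(z'))\ge d(z,z'),
\end{equation}
and in particular $g$ is injective.

Let $C\subseteq Z$ be a Cantor manifold of dimension $q$, as in (D3).

\smallskip
\emph{The case $q=1$.} Here necessarily $e=1$ and $K=\emptyset$. The set $C$ is connected and has more than one point. So $g(C)$ is a connected subset of $T$ with more than one point, and contains a nontrivial segment. By \eqref{eq:expand}, the restriction of $g^{-1}$ to this segment is a nonconstant Lipschitz path in $X$. This contradicts $e=1$.

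\smallskip
\emph{The case $q\ge2$.} By (D2), the union of $K$ with a single point has dimension at most $q-2$. Hence $C\setminus K$ contains two distinct points $z_0,z_1$. Let $\pi$ be the nearest-point projection of $T$ onto the segment from $g(z_0)$ to $g(z_1)$. It is continuous, and it is locally constant off the segment.

Choose an interior point $c$ of the segment outside the countable set $\pi(Q)$. The set $\pi^{-1}(c)\setminus\{c\}$ is open in $T$ and misses $Q$. It therefore misses the image of $g$, which lies in the closure of $Q$ in $T$. As $g$ is injective, the set $P=\{z\in C\setminus K:\pi(g(z))=c\}$ has at most one point.

For $i=0,1$, let $C_i$ consist of the points $z\in C\setminus K$ for which $\pi(g(z))$ lies strictly on the same side of $c$ as $g(z_i)$. These two sets are nonempty, disjoint and relatively open in $C\setminus K$. Hence
\[
W_i=\{z\in C: d(z,C_i)<d(z,C_{1-i})\}\qquad(i=0,1)
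\]
are disjoint open subsets of $C$ with $C_i\subseteq W_i$. The closed set $S=C\setminus(W_0\cup W_1)$ lies in $K\cup P$, so $\dim S\le q-2$. But $C\setminus S$ is disconnected, contradicting (D3).
\end{proof}

\subsection{The Number of Trees for Bounded Distortion}

\begin{corollary}\label{cor:euclid}
For every $D\ge2$ and every $\alpha$, some finite subset of $\R^D$ has no $(\alpha,D-1)$-tree cover. Consequently, for every $\alpha$, there are metrics of doubling constant at most $\lambda$ that require $\lfloor\log_4\lambda\rfloor$ trees for distortion $\alpha$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:dim} to $[0,1]^D$, with any norm. In a subset of $\ell_\infty^D$, every ball of radius $2r$ is covered by $4^D$ balls of radius $r$ centered in the subset.
\end{proof}

The \emph{Assouad dimension} of a metric space is the infimum of the numbers $s$ for which there is a constant $c$ such that, for all $0<r\le R$, each ball of radius $R$ contains at most $c(R/r)^s$ points with pairwise distances greater than $r$. It is finite exactly for doubling spaces, and equals $D$ for $\R^D$.

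\begin{theorem}\label{thm:doubling}
For every real $s\ge0$, the least $k$ such that all metric spaces of Assouad dimension at most $s$ are $k$-coverable is $\lfloor s\rfloor+1$.
\end{theorem}

\begin{proof}
Let $D=\lfloor s\rfloor$. The upper bound combines two known results. By \cite{LR15}, the Nagata dimension is at most the Assouad dimension. So there is a constant $c$ such that, for each $r>0$, the space is a union of $D+1$ sets whose $r$-components have diameter at most $cr$. This property passes to subsets. By \cite[Theorem 3.1]{LPTT26}, a finite space with this property has a tree cover of size $D+1$ and distortion $12(3c+2)^2$.

For the lower bound, assume $D\ge1$. The function $\omega(u)=u(1+\ln(1/u))$, with $\omega(0)=0$, is increasing and concave on $[0,1]$. So $d(x,y)=\omega(\|x-y\|_\infty)$ is a metric on $[0,1]^D$, and it induces the usual topology. For $0<u\le v\le1$,
\[
\frac{\omega(v)}{\omega(u)}\ge\frac{v/u}{1+\ln(v/u)} .
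\]
A ball of radius $\omega(v)$ contains at most $(2v/u+1)^D$ points with pairwise distances greater than $\omega(u)$. Hence the Assouad dimension is at most $D$.

Since $\omega(u)/u\to\infty$ as $u\to0$, a path that is Lipschitz for $d$ has Euclidean derivative zero everywhere, and is constant. By the second part of Theorem~\ref{thm:dim}, this space is not $D$-coverable.
\end{proof}

\section{Open Problems}\label{sec:open}
The following questions are not settled here.
\begin{enumerate}
\item General metrics: the optimal exponent for $k$ trees lies between $(1+o(1))/k^2$ and $(4+o(1))/k^2$. What is the right constant?
\item Ramsey covers: when $k$ grows with $n$, is any part of the factor $k$ in Theorem~\ref{thm:ramsey} avoidable?
\item Euclidean spaces: the number of trees needed for bounded distortion in $\R^D$ is $D$ or $D+1$. Which is it for $D\ge3$? Also, our compactness argument gives no rate. Must the distortion of $D-1$ trees grow polynomially in $n$?
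\end{enumerate}

\end{document}
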